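\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Mutually avoiding random walks on random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when $k\ge2$ independent simple random walks are started from stationarity on a uniform planar map with $n$ edges, the probability that they reach the root without intersecting is asymptotic to an explicit constant times $n^{-(2k-1)/4}$. These are the exponents that Duplantier predicted in 1998 in his quantum gravity derivation of the Brownian intersection exponents. They come from an exact formula, valid for all sizes and all weights on the vertex degrees, that remains unchanged if the walks are replaced by other local explorations.

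The formula also gives: (i) the asymptotics of the partition function of $k$ mutually avoiding walks issued from the root, (ii) an algebraic generating function for cut times, and (iii) new exponents $(2k-1)/(2\alpha)$ for walks on the duals of $\alpha$-stable maps.

The proofs are discrete and use neither an embedding of the map nor an invariance principle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

We begin with a few words on the prediction that we are going to prove, and on what is known about random walks on random maps.

\subsubsection{Intersection exponents and quantum gravity}

The probability that $k\ge2$ independent planar Brownian motions cross an annulus of large aspect ratio $R$ without intersecting each other decays like $R^{-\xi_k}$. The value $\xi_k=(4k^2-1)/12$ was conjectured by Duplantier and Kwon \cite{DK} and proved by Lawler, Schramm and Werner \cite{LSW} using SLE.

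In between, Duplantier \cite{Dup} had explained this formula in a very different way. He placed the walks on a random planar lattice and argued, via a non-rigorous replacement of the walks by trees, that the cost of mutual avoidance on a lattice of size $n$ is $n^{-\Delta_k}$, where
\begin{equation}\label{eq:Delta}
\Delta_k:=\frac{2k-1}{4}.
\end{equation}
The Knizhnik--Polyakov--Zamolodchikov (KPZ) relation \cite{KPZ}, which here reads $\xi=2\Delta(2\Delta+1)/3$, then turns $\Delta_k$ into $\xi_k$. The SLE proof establishes the conclusion of this argument, but it says nothing about its first step. As far as we know, \eqref{eq:Delta} had not been proved for simple random walks on a uniform map for any $k\ge2$.

\subsubsection{Random walks and peeling}

A peeling process \cite{Angel,Budd,Curien} reveals a random map one edge or one face at a time, and the evolution of the boundary length does not depend on the order in which this is done. The work closest to ours is that of Benjamini and Curien \cite{BC}, who had the idea of peeling along one simple random walk. They controlled its pioneer points in this way, and they compared their estimates with the KPZ prediction for the disconnection exponent, which is the case $k=1$ of \eqref{eq:Delta}. Walks on maps with large faces or large degrees were studied by related methods in \cite{CM}.

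The spectral dimension and the displacement exponent of the walk on the uniform infinite triangulation are now known \cite{GM,GH}. Invariance principles have been obtained for mated-CRT maps \cite{GMS}, and in recent preprints for other decorated maps, see for instance \cite{OAI}. These results describe typical behavior, whereas \eqref{eq:Delta} is about an event of polynomially small probability.

\subsection{Main results}

All our maps are finite, connected, planar and rooted at a corner, and loops and multiple edges are allowed. The root vertex is called $o$. At each step, a simple random walk crosses a uniformly chosen half-edge incident to its current position. Probabilities and expectations refer to the map and the walks together, unless stated otherwise.

\subsubsection{Walks on uniform maps}

Let $\CM_n$ be uniformly chosen among the $m_n$ maps with $n$ edges. Here is our first statement:

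\begin{theorem}[Intersection exponents on uniform maps]\label{thm:in}
Fix $k\ge2$. Given $\CM_n$, run $k$ independent simple random walks started from the stationary distribution, and let $R_i$ be the set of vertices that the $i$th walk visits strictly before hitting $o$. Then, as $n\to\infty$,
\[
\p[R_1,\dots,R_k\text{ are non-empty and pairwise disjoint}]\sim B_k\,n^{-\Delta_k},
\]
where $B_k=3^{5/2}\,2^{k-4}\,k(k-1)\,\Gamma(k/2-3/4)/\sqrt\pi$.
\end{theorem}

One can also let the walks run away from the root. As in \cite{Dup}, one then sums over their lengths. For independent simple random walks $X^1,\dots,X^k$ started from $o$, let $N_k$ be the number of $k$-tuples of positive integers $(n_1,\dots,n_k)$ such that the sets $X^i[1,n_i]$ are pairwise disjoint and do not contain $o$.

\begin{theorem}[Walks issued from the root]\label{thm:out}
For each $k\ge2$, one has $\E[N_k]\sim A_k\,n^{k-\Delta_k}$ on $\CM_n$, where the constant $A_k\in(0,\infty)$ is given by \eqref{eq:Ak}.
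\end{theorem}

If the $k$-tuple $(n,\dots,n)$ is counted in $N_k$, then $N_k\ge n^k$. So the probability that the walks avoid each other and the root during their first $n$ steps is at most $(A_k+o(1))n^{-\Delta_k}$.

When $k=2$, we are counting the time-windows in which a given step is a cut time, and the answer takes a particularly simple form:

\begin{corollary}[Cut times]\label{cor:cut}
Let $(X_j)_{j\in\mathbf Z}$ be a stationary simple random walk on $\CM_n$, and let
\[
S_n:=\sum_{i,j\ge0}\p\big[X[-i,0]\cap X[1,1+j]=\emptyset\big].
\]
Then, with $s=(1-\sqrt{1-12t})/6$,
\[
\sum_{n\ge1}m_nS_nt^n=\frac{s}{2t^2}\Big(1-4s-\sqrt{(1-2s)(1-6s)}\Big),
\]
and $S_n\sim\sqrt3\,\Gamma(1/4)\,n^{5/4}/(2\sqrt\pi)$.
\end{corollary}

\subsubsection{Walks on maps with large degrees}

Given parameters $t$, $u$ and $(q_j)_{j\ge1}$, we define the weight of a map $\m$ by
\begin{equation}\label{eq:weight}
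w(\m):=t^{\#\text{edges}}\,u^{\#\text{faces}}\prod_{v\ne o}q_{\deg v}.
\end{equation}
For $\alpha\in(1,2]$, let us take $t=1$,
\begin{equation}\label{eq:qalpha}
q_{2j}=\frac1\alpha\left|\binom\alpha j\right|\Big/\binom{2j-1}{j}\quad\text{for }j\ge2,
\end{equation}
and all other $q_j$ equal to $0$. Up to normalization, this is the family of weights of \cite{ABM}. When $\alpha=2$, all vertices other than $o$ have degree four. When $\alpha<2$, one obtains the duals of the stable maps of \cite{LGM}, whose geometry is studied in \cite{BuC}.

\begin{theorem}[Intersection exponents on dual stable maps]\label{thm:stable}
Fix $\alpha\in(1,2]$, an integer $k$ with $(k-1)(\alpha-1)>1/2$, and an even integer $d\ge k$. Choose a map with $n$ faces and $\deg o=d$, with probability proportional to its weight. Then, for some constant $C\in(0,\infty)$,
\[
\E[N_k]\sim C\,n^{k-(2k-1)/(2\alpha)}.
\]
\end{theorem}

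The condition on $k$ holds for all $k\ge2$ in the dilute phase $\alpha>3/2$. In general, it says that the power of $n$ in the theorem is larger than $1$.

\subsubsection{The exact formula and other explorations}

The previous results use very little about simple random walk. Let us describe the setting in which we will work.

An \emph{exploration} of a map starts from a corner $c$, and initially only the vertex of $c$ is visited. At each step, it selects a half-edge incident to a visited vertex and crosses it, and the vertex at the other end becomes visited. We label a half-edge at a visited vertex by the rank of this vertex in the order of discovery and by its position around the vertex, counted from $c$ or from the half-edge through which the vertex was discovered. The \emph{history} consists of the degrees of the visited vertices and of the labels of the successive selected half-edges and of their partners.

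A \emph{rule} gives the law of the next selection as a function of the history. We require that on any map and from any corner, the exploration almost surely ends up visiting all vertices. Simple random walk is an example, and so are breadth-first search, depth-first search and Eden growth.

Fix $k$ rules, which need not be equal. For corners $c_1,\dots,c_k$ of $\m$ that are not incident to $o$, run $k$ independent explorations from these corners until they reach $o$. Let $\Pi_k(\m)$ be the sum over $c_1,\dots,c_k$ of the probability that no vertex other than $o$ is visited by two of them, and put
\[
Z_{k,d}:=\sum_{\m:\ \deg o=d}w(\m)\,\Pi_k(\m).
\]

We express this formal power series in $t$ using the standard series of map enumeration. Let $U(x):=\sum_{j\ge1}q_jx^{j-1}$, and let $s$ and $r$ be the series in $t$ without constant term that solve
\begin{equation}\label{eq:sr}
s=t\,[z^0]\,U(z+s+r/z),\qquad r=tu+t\,[z^{-1}]\,U(z+s+r/z).
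\end{equation}
We set
\begin{equation}\label{eq:DQ}
D(x):=(x-s)^2-4r,\qquad Q(x):=1-t\,\big[U(x)D(x)^{-1/2}\big]_{\ge0}.
\end{equation}
Here $D^{-1/2}=x^{-1}+\cdots$ is expanded in powers of $1/x$, and $[\,\cdot\,]_{\ge0}$ keeps the non-negative powers of $x$. Finally, $\sigma$ denotes the semicircle law with mean $s$ and variance $r$, that is,
\[
\int f\,d\sigma=\frac2\pi\int_0^\pi f(s+2\sqrt r\cos\theta)\sin^2\theta\,d\theta .
\]
This is applied term by term when $f$ is a power series.

\begin{theorem}[Exact formula]\label{thm:exact}
For all $d\ge k\ge1$ and for any choice of the $k$ rules,
\[
Z_{k,d}=\frac{d!}{(d-k)!}\,\frac rt\int x^{d-k}\Big(\frac{x+s}{Q(x)}-x\Big)^kQ(x)\,d\sigma(x).
\]
\end{theorem}

In particular, on a uniform map with prescribed vertex degrees, the probability that $k$ explorations started from uniform corners reach the root without intersecting does not depend on their rules.

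\subsection{Remarks and outlook}

\begin{enumerate}
\item The proof has two steps. We first compute the total weight of the hulls that one exploration can have produced when it is about to leave its hull. We then observe that a mutually avoiding configuration consists of $k$ such hulls attached to $o$ and of one unconstrained map. The second step has the same shape as the ``watermelon'' computations of \cite{DKo,Dup}. What makes it work for actual random walks is that they are run \emph{towards} the root, so that the first step becomes a peeling computation in the sense of \cite{BC}.

\item Lawler and Werner \cite{LW} showed that in the continuum, conformal invariance and locality force different processes to share their intersection exponents. Theorem~\ref{thm:exact} is an exact discrete counterpart of this phenomenon.

\item Our statements concern walks that are stopped at the root or summed over their lengths. For a deterministic number of steps, we only obtain the upper bound stated after Theorem~\ref{thm:out}. We also do not treat the other exponents of \cite{Dup}, for packets of walks that may intersect within each packet.
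\end{enumerate}

\section{Background}

\subsection{Maps, fillings and Tutte's equation}

A map with $n\ge1$ edges has $2n$ corners, and the vertex of a uniform corner has the stationary distribution of the walk. By Tutte's formula \cite{Tutte},
\begin{equation}\label{eq:mn}
m_n=\frac{2\cdot3^n(2n)!}{n!\,(n+2)!}\sim\frac2{\sqrt\pi}\,12^nn^{-5/2}.
\end{equation}

Let $W_\ell$ be the total weight of the maps with $\deg o=\ell$, so that $W_0=u$, and let $W(x):=\sum_{\ell\ge0}W_\ell x^{-\ell-1}$. We compute with power series in $t$ whose coefficients are Laurent series in $x$ with finitely many negative powers. Since $W_\ell=O(t^{\ell/2})$, the series $W$ is of this kind. For the same reason, the linear functional defined by $\langle x^\ell\rangle:=W_\ell$ can be applied to any power series in $x$ and $t$.

The series $W_\ell$ will appear in the following way. Suppose that $\ell$ unpaired half-edges, which we call \emph{legs}, point into one face of a connected map, and that one of them is singled out if $\ell\ge1$. A \emph{filling} is a way of adding vertices and edges in this face so that all legs get paired and the map remains connected. Collapsing the complement of the face to a point identifies the fillings with the maps whose root has degree $\ell$. So $W_\ell$ is the total weight of the fillings, when one counts the vertices, edges and faces that lie in the filled region.

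The edge that follows the root corner either leads to another vertex, and can be contracted, or is a loop that splits the map into two. This gives Tutte's equation
\[
W_\ell=t\sum_{j\ge1}q_jW_{\ell+j-2}+t\sum_{i+j=\ell-2}W_iW_j\qquad(\ell\ge1),
\]
which determines $W$ order by order in $t$. Equivalently, the square of
\[
Y(x):=x-tU(x)-2tW(x)
\]
contains no negative power of $x$. The solution is classical, and we recall the short verification in order to fix our normalization.

\begin{known}[see \cite{BeC,BDG,Budd}]\label{thm:onecut}
One has $Y=Q\sqrt D$ and $\partial_uW=D^{-1/2}$. Moreover, for every power series $f$,
\begin{equation}\label{eq:bracket}
\langle f\rangle=\frac rt\int fQ\,d\sigma .
\end{equation}
\end{known}

\begin{proof}
For every power series $f$, one has $[x^{-1}](fD^{-1/2})=[z^0]f(z+s+r/z)$. By the symmetry $z\mapsto r/z$, this gives $[x^{-1}]((x-s)fD^{-1/2})=2[z^{-1}]f(z+s+r/z)$. For $f=x-tU$, these two quantities are equal to $0$ and $2tu$ by \eqref{eq:sr}. Hence
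\[
(x-tU)D^{-1/2}=Q+2tu\,x^{-2}+\text{lower powers of }x.
\]
So $x-tU-Q\sqrt D=2t\widetilde W$, where $\widetilde W$ is $u/x$ plus lower powers of $x$. Since $Q^2D$ has no negative power, $\widetilde W$ solves Tutte's equation, and therefore $\widetilde W=W$.

Differentiating Tutte's equation shows that $Y\partial_uW$ has no negative power. Together with the leading term $1/x$, this determines $\partial_uW$ order by order in $t$, and $D^{-1/2}$ has both properties. Finally, $\langle f\rangle=[x^{-1}](fW)=-[x^{-1}](fQ\sqrt D)/(2t)$, and \eqref{eq:bracket} follows from the Stieltjes transform of the semicircle law:
\begin{equation}\label{eq:stieltjes}
r\int\frac{d\sigma(x)}{y-x}=\frac{y-s-\sqrt{D(y)}}2 .
\end{equation}
\end{proof}

\subsection{Extracting coefficients}

We say that a power series is \emph{continuable at $t_c>0$} if it extends analytically to a domain of the form
\[
\{t\ne t_c:\ |t|<t_c+\delta,\ |\arg(1-t/t_c)|<\pi/2+\delta\},\qquad\delta>0 .
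\]

\begin{known}[Corollary VI.1 from \cite{FS}]\label{thm:transfer}
Suppose that $f$ is continuable at $t_c$, and that $f(t)\sim c\,(1-t/t_c)^{-b}$ as $t\to t_c$ in such a domain, where $c\neq0$ and $b\notin\{0,-1,-2,\dots\}$. Then $[t^n]f\sim c\,t_c^{-n}n^{b-1}/\Gamma(b)$.
\end{known}

\section{The hull of one exploration}

In this section we fix one rule.

\subsection{Pieces, hulls and arms}

A \emph{piece} is a connected planar map with a marked corner and with $p\ge1$ legs, all of which point into the same face. We call it the outer face. The weight of a piece is the product of $t$ for each edge, of $u$ for each face other than the outer one, and of $q_{\deg v}$ for each vertex $v$. Legs are not edges, but they do count in the degrees.

Consider an exploration after a certain number of steps, and let $\Gamma$ be the connected map made of the visited vertices and the crossed edges. Let $z$ be a point of the sphere that is not on $\Gamma$, and let $f$ be the face of $\Gamma$ that contains it. The \emph{hull seen from $z$} consists of:
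\begin{itemize}
\item the map $\Gamma$, marked at the starting corner;
\item all vertices and edges that lie in the faces of $\Gamma$ other than $f$;
\item the half-edges at the vertices of $\Gamma$ that point into $f$, viewed as legs.
\end{itemize}
A step is called \emph{pioneer} if the selected half-edge is a leg of the current hull. The first step is always a pioneer step. A step that is not a pioneer step changes neither $f$ nor the hull.

An \emph{arm} is a pair $(K,\gamma)$, where $K$ is a piece and $\gamma=(h_1,\dots,h_{j+1})$, with $j\ge0$, is a sequence of selections of an exploration started from the marked corner of $K$, such that:
\begin{itemize}
\item $h_1,\dots,h_j$ are not legs of $K$, and $h_{j+1}$ is a leg of $K$, called the \emph{tip};
\item the hull of the first $j$ steps, seen from a point of the outer face, is $K$.
\end{itemize}
The probability that the rule makes the selections $\gamma$ can be read off from $(K,\gamma)$. It does not depend on what the legs may later be attached to. The weight of the arm is the product of this probability and of the weight of $K$. We let $g_p$ be the total weight of the arms with $p$ legs, and we set
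\[
G(x):=t\sum_{p\ge1}g_px^{p-1}.
\]
These are well-defined series in $t$. Indeed, there are finitely many pieces with given numbers of edges and legs, and for a given piece the possible $\gamma$ correspond to disjoint events.

\subsection{The weight of the arms does not depend on the rule}

Let us agree that $q_j=0$ for $j\le0$ and that $W_\ell=0$ for $\ell<0$.

\begin{lemma}\label{lem:rec}
For every $p\ge1$,
\begin{equation}\label{eq:rec}
g_p=q_p+t\sum_{p'\ge1}g_{p'}\big(q_{p-p'+2}+2W_{p'-p-2}\big).
\end{equation}
\end{lemma}

\begin{proof}
If $j=0$, then $K$ is a single vertex with $p$ legs and a marked corner. Summing over $h_1$ gives the term $q_p$.

Suppose now that $j\ge1$. All hulls will be seen from the outer face of $K$. Let $i$ be the last pioneer step among $1,\dots,j$, let $K'$ be the hull of the first $i-1$ steps, and let $\gamma'=(h_1,\dots,h_i)$. Then $(K',\gamma')$ is an arm, and we call $p'$ its number of legs. The steps $i+1,\dots,j$ do not change the hull, so that the hull after step $i$ is already $K$. There are two ways in which $K$ can be obtained from $K'$:
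\begin{itemize}
\item The tip $h_i$ leads to a vertex that had not been visited. If its degree is $e$, then its $e-1$ other half-edges become legs. So $p=p'+e-2$, and the weight of the piece is multiplied by $tq_e$.
\item The tip $h_i$ is paired with another leg of $K'$. The new edge cuts the outer face of $K'$ into two parts. One of them is the outer face of $K$, and the other one is filled. If the filled part contains $\ell$ legs of $K'$, then $p=p'-2-\ell$. These $\ell$ legs can lie on either side of the tip. After summing over the side and over the filling, the weight of the piece is multiplied by $2tW_\ell$.
\end{itemize}

Conversely, fix an arm $(K',\gamma')$ for which $\gamma'$ has positive probability, and one of these operations, leading to a piece $K$ with $p\ge1$ legs. The arms $(K,\gamma)$ that correspond to these data are exactly those obtained by continuing the exploration in $K$ until it selects a leg of $K$ for the first time.

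This time is almost surely finite. Indeed, if we attach a leaf to each leg of $K$, we obtain a map on which the rule has to visit these leaves. The conditional probabilities of the possible continuations therefore add up to $1$, and \eqref{eq:rec} follows.
\end{proof}

Note that the exploration may spend a long time in the filled regions between two pioneer steps. It is the summation over these excursions that makes the rule disappear from \eqref{eq:rec}.

We can now solve the recursion. The identity $Y=Q\sqrt D$ plays the role of a Wiener--Hopf factorization, as in the analysis of the peeling process in \cite{Budd,Curien}.

\begin{proposition}[Generating function of the arms]\label{prop:G}
For every rule,
\[
G(x)=\frac{x+s}{Q(x)}-x .
\]
\end{proposition}

\begin{proof}
Multiplying \eqref{eq:rec} by $tx^{p-1}$ and summing over $p\ge1$ gives
\[
G=tU+\big[tx^{-1}(U+2W)G\big]_{\ge0}.
\]
This equation determines the power series $G$ order by order in $t$, and it can be rewritten as $[x^{-1}YG]_{\ge0}=tU$.

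Let $\widetilde G:=(x+s)/Q-x$, which is a power series in $x$ and $t$ because $Q=1+O(t)$. By Theorem~\ref{thm:onecut},
\[
x^{-1}Y\widetilde G=(x+s)\,x^{-1}\sqrt D-Y .
\]
Since $x^{-1}\sqrt D=1-s/x+\text{lower powers}$, the non-negative part of the first term is $x$. That of $Y$ is $x-tU$. Hence $[x^{-1}Y\widetilde G]_{\ge0}=tU$, and $G=\widetilde G$.
\end{proof}

\section{Mutually avoiding explorations}

\subsection{Proof of Theorem~\ref{thm:exact}}

Consider a map with $\deg o=d$, and $k$ explorations that are stopped when they reach $o$ and that have no other vertex in common. Let $\Gamma_i$ be the map traced by the $i$th exploration before its last step, let $f_i$ be the face of $\Gamma_i$ that contains $o$, and let $K_i$ be the hull seen from $o$. The last step selects a leg of $K_i$, so that we get an arm $(K_i,\gamma_i)$. We call $p_i$ its number of legs.

Let us first check that the hulls are disjoint. Take $i\ne j$. The union of $\Gamma_j$, of the last edge of the $j$th exploration and of $o$ is connected and does not meet $\Gamma_i$. Hence $\Gamma_j\subset f_i$, and in the same way $\Gamma_i\subset f_j$. The complement of $f_j$ in the sphere is connected, it contains $\Gamma_j$, and it does not meet $\Gamma_i$. It is therefore contained in $f_i$, which is what we wanted.

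Now consider the connected map formed by $o$, by the $k$ hulls and by the $k$ edges that join their tips to $o$. These edges are bridges of this map. So the remaining legs of the hulls and the $d-k$ other half-edges at $o$ all point into one and the same face. Their number is
\[
\ell=d-k+\sum_{i=1}^k(p_i-1),
\]
and the rest of the original map is a filling of this face. If $\ell\ge1$, we single out the first leg that comes after the root corner in the contour of the face. We have thus associated with our configuration:
\begin{itemize}
\item an injection from $\{1,\dots,k\}$ into the $d$ half-edges at $o$;
\item one arm $(K_i,\gamma_i)$ for each $i$;
\item a filling of a face with $\ell$ legs.
\end{itemize}

Conversely, any such data can be glued into a map, in which $\gamma_i$ is an exploration that reaches $o$ at its last step and not before. The $k$ explorations visit disjoint sets of vertices apart from $o$, since each of them stays in its own piece. The hull of the $i$th one seen from $o$ is $K_i$, because $o$ lies in the outer face of $K_i$. Note that there is no constraint on the filling: it may well create edges between two pieces, but these edges are not crossed.

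The correspondence is therefore a bijection. The weights multiply, with one additional factor $t$ for each tip, so that
\[
Z_{k,d}=\frac{d!}{(d-k)!}\sum_{p_1,\dots,p_k\ge1}W_{d-k+\sum_i(p_i-1)}\prod_{i=1}^k(tg_{p_i})
=\frac{d!}{(d-k)!}\,\big\langle x^{d-k}G(x)^k\big\rangle .
\]
Here we have used that $G$ is the same for the $k$ rules. Proposition~\ref{prop:G} and \eqref{eq:bracket} conclude the proof. \qed

\subsection{Time-reversal}

From now on, all the explorations are simple random walks.

\begin{lemma}\label{lem:rev}
On a fixed map $\m$ with $\deg o=d\ge1$, the expectation of $N_k$ is $d^{-k}\Pi_k(\m)$.
\end{lemma}

\begin{proof}
Consider a path, viewed as a sequence of oriented edges, that starts from $o$ and then visits $v_1,\dots,v_j\ne o$. The walk from $o$ follows it with probability $(d\deg v_1\cdots\deg v_{j-1})^{-1}$. The walk from $v_j$, stopped at $o$, follows the reversed path with probability $(\deg v_1\cdots\deg v_j)^{-1}$. The sum of this second probability over the $\deg v_j$ corners at $v_j$ is $d$ times the first one. It remains to sum over the $k$-tuples of such paths that have only $o$ in common.
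\end{proof}

\section{Uniform maps}

\subsection{The generating functions}

We now take $u=1$ and $q_j=1$ for all $j$, so that $U(x)=1/(1-x)$. The system \eqref{eq:sr} becomes
\[
s=\frac t{\sqrt{D(1)}},\qquad r=t+\frac t2\Big(\frac{1-s}{\sqrt{D(1)}}-1\Big).
\]
Its solution is given by
\[
t=s(1-3s),\qquad r=s(1-2s)=t+s^2,
\]
for which $D(1)=(1-3s)^2$. In other words, $s=(1-\eta)/6$ with $\eta:=\sqrt{1-12t}$. Since $[UD^{-1/2}]_{\ge0}=U/\sqrt{D(1)}$, we get
\[
Q(x)=\frac{1-s-x}{1-x},\qquad G(x)=\frac s{1-s-x}.
\]

Let $(\omega_d)_{d\ge k}$ be a bounded non-negative sequence that is not identically zero, and put
\[
Z(t):=\sum_{d\ge k}\omega_dZ_{k,d},\qquad H(x):=\sum_{d\ge k}\omega_d\frac{d!}{(d-k)!}x^{d-k}.
\]
The function $H$ is analytic in the unit disk, and Theorem~\ref{thm:exact} reads
\begin{equation}\label{eq:Zunif}
Z(t)=\frac{rs^k}t\int\frac{H(x)}{1-x}\,(1-s-x)^{1-k}\,d\sigma(x).
\end{equation}
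The integrand is a convergent power series in $(s,x)$ near the origin, so that \eqref{eq:Zunif} is an identity between analytic functions for small $t$.

\begin{proposition}\label{prop:asym}
For $k\ge2$,
\[
\frac{[t^n]Z}{m_n}\sim\kappa_k\,H(5/6)\,n^{k-\Delta_k},\qquad\text{where}\quad
\kappa_k:=\frac{3^{3/2-k}\,2^{k-5}\,\Gamma(k/2-3/4)}{\sqrt\pi\,(k-2)!}.
\]
\end{proposition}

\begin{proof}
The series $s$ and $r$ have positive coefficients in all degrees $n\ge1$, and their values at $t=1/12$ are $1/6$ and $1/9$. So if $|t|\le1/12$ and $t\ne1/12$, then $|s|<1/6$, and $x=s+2\sqrt r\cos\theta$ satisfies $|x|<5/6$. The integral in \eqref{eq:Zunif} is an even function of $\sqrt r$. It follows that $Z$ is analytic in a neighborhood of every such $t$.

Let us now take $t\notin[1/12,\infty)$ close to $1/12$, so that $\eta$ is small and $|\arg\eta|<\pi/2$. We write
\[
Z=\int_0^\pi a(\eta,\theta)\,b(\eta,\theta)^{1-k}\sin^2\theta\,d\theta,
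\qquad a=\frac2\pi\,\frac{rs^k}t\,\frac{H(x)}{1-x},\qquad b=1-s-x .
\]
Both $a$ and $b$ are analytic in $\eta$ near $0$, uniformly in $\theta$, and $a(0,0)=(16/\pi)6^{-k}H(5/6)$. Furthermore,
\[
b=(1-2s-2\sqrt r)+2\sqrt r\,(1-\cos\theta),
\]
with $1-2s-2\sqrt r=\eta/2+O(\eta^2)$ and $2\sqrt r=2/3+O(\eta)$. Hence $|b|\ge c(|\eta|+\theta^2)$ for some $c>0$. In particular $b$ does not vanish, and by compactness $Z$ is continuable at $1/12$.

We differentiate once, so that the main term diverges even when $k=2$. Since $\partial_\eta b=1/2+O(|\eta|+\theta^2)$,
\[
\frac{dZ}{d\eta}=-\frac{k-1}2\int_0^\pi a\,b^{-k}\sin^2\theta\,d\theta
+O\Big(\int_0^\pi(|\eta|+\theta^2)^{1-k}\theta^2\,d\theta\Big).
\]
The error term is $O(1+|\eta|^{5/2-k})=o(|\eta|^{3/2-k})$. In the main term, we set $\theta=|\eta|^{1/2}y$ and use dominated convergence, with the bound $Cy^2(1+y^2)^{-k}$, along sequences for which $\arg\eta$ converges. This shows that, uniformly in $\arg\eta$,
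\[
\frac{dZ}{d\eta}\sim-\frac{k-1}2\,a(0,0)\int_0^\infty\frac{\theta^2\,d\theta}{(\eta/2+\theta^2/3)^k}
=-\frac{3^{3/2-k}\,\Gamma(k-3/2)}{\sqrt{2\pi}\,(k-2)!}\,H(5/6)\,\eta^{3/2-k}.
\]
Since $d\eta/dt=-6/\eta$, Theorem~\ref{thm:transfer} applies to $Z'(t)$ with the exponent $k/2-1/4$, and it gives
\[
[t^n]Z\sim\frac{3^{3/2-k}\,\Gamma(k-3/2)}{2\sqrt{2\pi}\,(k-2)!\,\Gamma(k/2-1/4)}\,H(5/6)\,12^nn^{k/2-9/4}.
\]
We conclude using \eqref{eq:mn} and the duplication formula
\[
\sqrt\pi\,\Gamma(k-3/2)=2^{k-5/2}\,\Gamma(k/2-3/4)\,\Gamma(k/2-1/4).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:in} and~\ref{thm:out} and of Corollary~\ref{cor:cut}}

These correspond to three choices of the sequence $\omega$.

\begin{itemize}
\item Take $\omega_d=1$. The probability in Theorem~\ref{thm:in} is
\[
(2n)^{-k}\,\E[\Pi_k(\CM_n)]=(2n)^{-k}\,[t^n]Z/m_n .
\]
Here $H(x)=k!\,(1-x)^{-k-1}$, and $2^{-k}\kappa_k\,k!\,6^{k+1}=B_k$.

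\item Take $\omega_d=d^{-k}$. By Lemma~\ref{lem:rev}, $\E[N_k]=[t^n]Z/m_n$. This proves Theorem~\ref{thm:out} with
\begin{equation}\label{eq:Ak}
A_k=\kappa_k\sum_{d\ge k}\frac{d!}{d^k\,(d-k)!}\Big(\frac56\Big)^{d-k}.
\end{equation}

\item For the corollary, note that the step from $X_0$ to $X_1$ follows a uniform oriented edge. Since the law of $\CM_n$ is invariant under uniform re-rooting, we can assume that this is the root edge. Inserting a new root vertex in the middle of this edge is a bijection onto the maps $\m$ with $n+1$ edges and $\deg o=2$.

Two disjoint paths from $X_0$ and $X_1$ do not use the root edge. They therefore correspond to two paths from $o$ in $\m$ of the kind counted in $N_2$, with prescribed first steps. These first steps have probability $1/4$, and they can be prescribed in two ways. So the contribution of the map to $m_nS_n$ is twice the expectation of $N_2$ on $\m$, which is $\Pi_2(\m)/2$ by Lemma~\ref{lem:rev}. Hence $\sum_nm_nS_nt^n=Z_{2,2}/(2t)$.

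By \eqref{eq:Zunif}, \eqref{eq:stieltjes} and the identity $D(1-s)=(1-2s)(1-6s)$,
\[
Z_{2,2}=\frac{2rs}t\int\Big(\frac1{1-s-x}-\frac1{1-x}\Big)d\sigma(x)
=\frac st\Big(1-4s-\sqrt{(1-2s)(1-6s)}\Big).
\]
Finally, Proposition~\ref{prop:asym} with $\omega_d=\mathbf 1_{d=2}$ and $H=2$ gives $S_n\sim12\kappa_2n^{5/4}$, which is the claimed equivalent. \qed
\end{itemize}

\begin{remark}
The first coefficients can be checked by hand. For $k=d=1$ there is nothing to avoid, and the formula gives $Z_{1,1}=s^2/t=t+6t^2+45t^3+\cdots$, in agreement with the count $(2n-1)m_{n-1}$ of the starting corners. The series of Corollary~\ref{cor:cut} begins with $t+13t^2$. Among the five maps with two edges whose root edge is not a loop, the double edge contributes $1$ and each of the four others contributes $3$.
\end{remark}

\section{Maps with large degrees}

We now prove Theorem~\ref{thm:stable}. With the weights \eqref{eq:qalpha}, all vertices other than $o$ have degree at least four. The coefficients of $u^n$ on both sides of Theorem~\ref{thm:exact} are then polynomials in $t$, so that we can set $t=1$. Since $U$ is odd, we have $s=0$, and \eqref{eq:sr} becomes $u=\varphi(r)$, where
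\[
\varphi(r):=r-\sum_{j\ge2}q_{2j}\binom{2j-1}jr^j=\frac{1-(1-r)^\alpha}\alpha .
\]
Thus $\eps:=1-r=(1-\alpha u)^{1/\alpha}$. We will use the following expression for $Q$, which is checked in the appendix.

\begin{lemma}\label{lem:Q}
One has $Q(x)=\int_0^1\varphi'\big(rv^2+x^2(1-v^2)/4\big)\,dv$.
\end{lemma}

For $x=2\sqrt r\cos\theta$, this reads
\begin{equation}\label{eq:Qalpha}
Q=\int_0^1\big(\eps(1-\lambda)+\lambda\big)^{\alpha-1}dv,\qquad\lambda:=(1-v^2)\sin^2\theta ,
\end{equation}
and Theorem~\ref{thm:exact} gives, for small $u$,
\begin{equation}\label{eq:Zalpha}
Z_{k,d}=\frac{d!}{(d-k)!}\,\frac{(4r)^{d/2+1}}\pi\,I(\eps),\qquad
I(\eps):=\int_0^{\pi/2}(1-Q)^kQ^{1-k}\cos^d\theta\,\sin^2\theta\,d\theta .
\end{equation}

Fix $\vartheta\in(\pi/(2\alpha),\pi/2)$. When $|\arg\eps|\le\vartheta$, the integrand in \eqref{eq:Qalpha} has its argument in $[-\vartheta,\vartheta]$, so that $Q\ne0$. Hence $Z_{k,d}$ is analytic in the domain $|\arg(1-\alpha u)|<\alpha\vartheta$, and it is continuable at $1/\alpha$.

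If moreover $|\eps|\le1$, then $|\eps(1-\lambda)+\lambda|$ is comparable to $|\eps|+\lambda$. This last quantity lies between $(1-v^2)(|\eps|+\sin^2\theta)$ and $|\eps|+\sin^2\theta$. Since $-1<\alpha-2\le0$, we deduce that for $\theta\in[0,\pi/2]$,
\[
|Q|\asymp(|\eps|+\theta^2)^{\alpha-1},\qquad|\partial_\eps Q|\le C(|\eps|+\theta^2)^{\alpha-2}.
\]

Let $\beta:=(k-1)(\alpha-1)>1/2$. We have
\[
I'(\eps)=-\int_0^{\pi/2}(k-1+Q)(1-Q)^{k-1}Q^{-k}\,\partial_\eps Q\,\cos^d\theta\,\sin^2\theta\,d\theta .
\]
After the change of variables $\theta=|\eps|^{1/2}y$, the integrand is at most $C|\eps|^{1/2-\beta}y^2(1+y^2)^{-\beta-1}$, and this function of $y$ is integrable on $(0,\infty)$. By dominated convergence, as $\eps\to0$ in the sector,
\[
I'(\eps)=-(k-1)\int_0^\infty Q_0^{-k}\,\partial_\eps Q_0\,\theta^2\,d\theta+o(|\eps|^{1/2-\beta}),
\]
where $Q_0:=\int_0^1(\eps+(1-v^2)\theta^2)^{\alpha-1}dv$. The last integral over $\theta$ is analytic in $\eps$. By scaling, it is a positive constant times $\eps^{1/2-\beta}$ for $\eps>0$, and therefore in the entire sector.

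On the other hand, $|I(\eps)|\le C\int_0^{\pi/2}(|\eps|+\theta^2)^{-\beta}\theta^2d\theta=o(|\eps|^{1/2-\beta})$, so that the derivative of the prefactor in \eqref{eq:Zalpha} does not contribute to the leading order. Since $d\eps/du=-\eps^{1-\alpha}$, we get
\[
\partial_uZ_{k,d}\sim c_1\,(1-\alpha u)^{-(k(\alpha-1)-1/2)/\alpha}
\]
for some $c_1>0$. By Theorem~\ref{thm:transfer}, there is $c_2>0$ such that
\[
[u^n]Z_{k,d}\sim c_2\,\alpha^nn^{k-2-(2k+1)/(2\alpha)}.
\]

It remains to normalize. By Theorem~\ref{thm:onecut},
\[
\partial_uW_d=\binom d{d/2}r^{d/2}=\binom d{d/2}\big(1-(1-\alpha u)^{1/\alpha}\big)^{d/2}.
\]
Expanding this power shows that $[u^n]W_d\sim c_3\,\alpha^nn^{-2-1/\alpha}$ with $c_3>0$. Finally, by Lemma~\ref{lem:rev},
\[
\E[N_k]=d^{-k}\,\frac{[u^n]Z_{k,d}}{[u^n]W_d}\sim\frac{c_2}{c_3d^k}\,n^{k-(2k-1)/(2\alpha)},
\]
which completes the proof of Theorem~\ref{thm:stable}. \qed

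\appendix

\section{Proof of Lemma~\ref{lem:Q}}

When $s=0$, one has $D^{-1/2}=\sum_{i\ge0}\binom{2i}ir^ix^{-2i-1}$. So \eqref{eq:DQ} gives
\[
Q(x)=1-\sum_{j\ge2}q_{2j}\sum_{i+l=j-1}\binom{2i}ir^ix^{2l}.
\]
In the integral of the lemma, the coefficient of $-q_{2j}r^ix^{2l}$ for $i+l=j-1$ is
\[
j\binom{2j-1}j\binom{j-1}i4^{-l}\int_0^1v^{2i}(1-v^2)^l\,dv .
\]
The beta integral is equal to
\[
\frac{\Gamma(i+1/2)\,l!}{2\,\Gamma(j+1/2)}=\frac{2\cdot4^l\,(2i)!\,j!\,l!}{i!\,(2j)!},
\]
and the coefficient simplifies to $\binom{2i}i$, as required. \qed

\end{document}
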